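# Smooth Ergodic Potentials with Arbitrarily Many Degrees of Freedom

Claude

*Autonomous unpublished manuscript*

**Abstract.** Although the ergodic hypothesis was formulated for Newton's equations with many degrees of freedom, the smooth potentials known to satisfy it have only two. In this paper we construct, for every $n\ge3$, a smooth confining potential on $\mathbb R^n$ whose flow is ergodic, mixing, and Kolmogorov on every energy surface between the ground state and any prescribed energy.

---

Equilibrium statistical mechanics replaces time averages along solutions of $\ddot q=-\nabla V(q)$ with averages over an energy surface. For hard collisions this replacement rests on a deep theory (Sinai, 1970; Szász, 2017), but for smooth forces most of what we know points the other way. Generic Hamiltonians are not ergodic (Markus and Meyer, 1974), and smoothing hard collisions can create islands of stability in any dimension (Rapoport et al., 2008; Rom-Kedar and Turaev, 2022).

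Positive results have come with one of two restrictions. The first is to curve the kinetic energy, as in ergodic geodesic flows (Anosov, 1967; Burns et al., 2026). The second is to keep to two degrees of freedom. There, following Kubo (1976) and Knauf (1987), Donnay and Liverani (1991) found smooth potentials on the two-torus that are ergodic at a chosen energy. In higher dimensions Bálint and Tóth (2006) proved hyperbolicity, but not ergodicity, for a class of soft billiards. Can a smooth potential on Euclidean space, with as many degrees of freedom as we like, be ergodic at all?

In this paper we show that it can, and on a whole interval of energies at once. Near its minimum our potential is half the squared distance to a surface. A particle follows the chaotic geodesic flow of the surface while oscillating in the $n-2$ normal directions. The main difficulty is that the energies of these oscillations are adiabatic invariants to all orders, so that they might split the energy surface into invariant pieces.

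We begin by constructing the surface. We then rescale time to expose a partially hyperbolic flow on a noncompact space, and reduce ergodicity to accessibility. In the third section we prove accessibility by moving energy into and out of each oscillator, and we close with the limitations of the construction. Proofs of the lemmas are deferred to Appendix A.

## 1. Constructing Ergodic Potentials

### 1.1 Microcanonical Measures

Let $\Phi_\theta$ be the flow of $H=\frac12|\dot q|^2+V(q)$, where $\theta$ will always denote physical time. A compact regular level $H^{-1}(E)$ carries an invariant *microcanonical measure*, the normalized quotient of Lebesgue measure by $\mathrm dH$. The flow is *Kolmogorov* if the Pinsker $\sigma$-algebra of $\Phi_1$ is trivial, which implies mixing and ergodicity.

**Theorem 1.** *Let $n\ge3$ and $E_*>0$. There is a $V\in C^\infty(\mathbb R^n)$, with $\min V=0$ and $V\to\infty$ at infinity, such that every $E\in(0,E_*)$ is a regular value of $H$ and the flow on $H^{-1}(E)$ is Kolmogorov for the microcanonical measure. Such a potential also exists on every flat $n$-torus.*

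Multiplying $V$ by a constant, or dilating its argument, only rescales energy and time. It is therefore enough to construct $V$ on a bounded region and prove the claim for all sufficiently small $E$.

### 1.2 Potentials Induced by Embedded Surfaces

A particle bound tightly to a submanifold usually feels more than the induced metric. Varying normal frequencies create an effective potential (Rubin and Ungar, 1957; Takens, 1980), and curvature of the normal bundle creates a magnetic field (Froese and Herbst, 2001). Either would trap slow particles, so we eliminate both exactly.

Put $m=n-2$. Let $\Sigma_0\subset\mathbb R^3\subset\mathbb R^2\times\mathbb R^m$ be a closed connected surface containing an open disc $D$ of the plane $\mathbb R^2\times\{0\}$. Call a smooth, compactly supported $u:D\to\mathbb R^m$ *separated* if every point, with at most one exception, has a neighborhood on which at most one component $u_a$ is not identically zero.

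For small separated $u$, let $\Sigma$ be obtained from $\Sigma_0$ by replacing $D$ with the graph of $u$. Over $D$ it has the orthonormal normal frame
$$\nu_a=(-\nabla u_a,\mathbf e_a)\big/\sqrt{1+|\nabla u_a|^2},\qquad 1\le a\le m .$$
Outside $D$ we continue $\nu_1$ as the normal of $\Sigma_0$ in $\mathbb R^3$, and the other $\nu_a$ as constants. Locally at most one of these vectors varies, so $\langle\mathrm d\nu_a,\nu_b\rangle=0$. Hence $\mathrm d\nu_a=-S_a\,\mathrm dx$, where the $S_a$ are the shape operators.

Write points near $\Sigma$ as $q=x+\sum_ay_a\nu_a(x)$ and set $V=\frac12|y|^2$. Outside a thin tube, extend $V$ to a smooth proper function that is bounded away from zero. Let $p$ and $\eta$ be the momenta conjugate to $x$ and $y$, and put $z=y+i\eta$ and $S_y=\sum_ay_aS_a$. Since $\mathrm dq=(1-S_y)\,\mathrm dx+\sum_a\nu_a\,\mathrm dy_a$, at low energy we have
$$H=\tfrac12|z|^2+K,\qquad K=\tfrac12\big|(1-S_y)^{-1}p\big|^2. \tag{1}$$
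All small $E>0$ are regular values, and $\{p=0\}$ is an invariant null set in each level.

### 1.3 Choosing the Surface

Let $\varphi^t$ be the geodesic flow on the unit tangent bundle $S\Sigma$, with generator $X$. For $\xi=(x,v)\in S\Sigma$ define
$$\kappa_0=1,\qquad\kappa_a(\xi)=\tfrac32|S_av|^2\quad(1\le a\le m).$$
The function $\kappa_a$ will be the leading shift in the frequency of the $a$th oscillator. We start from the closed surface in $\mathbb R^3$ with Anosov geodesic flow constructed by Donnay and Pugh (2003).

**Lemma 2.** *There are $\Sigma_0$, a separated $u^0$, and a choice of origin $0\in D$ outside the support of $u^0$, such that the resulting surface has Anosov geodesic flow and has closed geodesics $\gamma_0,\dots,\gamma_m$ avoiding $0$ for which the matrix $\big(\int_{\gamma_b}\kappa_a\big)_{a,b=0}^m$ is invertible.*

A particle of speed $\rho$ resonates with features of size $\rho$, so we now add a few bumps at every scale. Choose distinct numbers $c_{a,\iota}$, for $1\le a\le m$ and $\iota\in\{0,1\}$, and a number $h<1/100$, such that the intervals $[c_{a,\iota}-2h,c_{a,\iota}+2h]$ are disjoint subsets of $(1.3,1.5)$. Let $U\ge0$ be a smooth radial function on $\mathbb R^2$, supported in $\{|x|\le h\}$, with $U(0)>0$. Define
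$$u_a(x)=u_a^0(x)+\sum_{j\ge j_0}\delta_j\sum_{\iota=0,1}U\big(2^jx-(\iota,c_{a,\iota})\big),\qquad\delta_j=2^{-(n_1+\dots+n_j)} .$$
Here $6\le n_1\le n_2\le\cdots$ are integers tending to infinity slowly, at a rate fixed in Lemma 8.

The bumps of scale $j$ lie inside the rectangle
$$Q_j=2^{-j}\big([-1,2]\times[1.3,1.5]\big),$$
and these rectangles are disjoint. Because $n_j\to\infty$, the map $u$ is smooth and separated. For large $j_0$ the geodesic flow remains Anosov and the $\gamma_b$ are untouched. This completes the definition of $\Sigma$ and $V$.

We will use two standard properties of Anosov geodesic flows (Klingenberg, 1974). They have no conjugate points, and their stable and unstable lines project isomorphically onto the line in $T_x\Sigma$ perpendicular to $v$.

## 2. Partial Hyperbolicity on Energy Surfaces

The hyperbolicity of (1) has rate proportional to $|p|$, and so it degenerates at $p=0$. In this section we restore uniformity by changing both time and the metric, at the cost of compactness.

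### 2.1 Rescaling the Flow

We carry physical time as an extra coordinate and work on
$$\mathcal M_E=\big(H^{-1}(E)\setminus\{p=0\}\big)\times\mathbb R,\qquad\mathcal M=\bigcup_{0<E<\varepsilon^2}\mathcal M_E .$$

**Lemma 3.** *For small $\varepsilon$, the set $\{H<4\varepsilon^2,\ p\ne0\}\times\mathbb R$ has coordinates $(\xi,\hat z,w,\theta)\in S\Sigma\times\mathbb C^m\times\mathbb R_+\times\mathbb R$ with the following properties. Here $R=w^{-1/2}$, and all norms refer to the product metric.*

1. *We have $2H=|\hat z|^2+R^2$ and $R=|p|(1+O(\sqrt H))$. The point $\xi$ is within $O(R)$ of $(x,p/|p|)$, and its footpoint is within $O(R\sqrt H)$ of $x$. The functions $x$, $p/|p|$, $\log|p|$ and $z$ have bounded first derivatives.*
2. *The field $Y=R^{-1}(X_H+\partial_\theta)$ equals $X+\sqrt w\,\partial_\theta+Y_1$. The field $Y_1$ and its first derivatives are $O(\sqrt H)$, and its second derivatives are bounded.*
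3. *We have $Y|\hat z_a|^2=O(R^6)$. Up to $O(R^5)$, the $\xi$-component of $Y$ is a function of $\xi$, $R$ and the $|\hat z_a|^2$ with bounded derivatives.*
4. *On $\mathcal M_E$ the field $Y$ preserves a measure $\mu=R\,g\,\mathrm d\xi\,\mathrm d\hat z\,\mathrm d\theta$, where $g>0$ is smooth and $\partial_\xi\log g$ is bounded.*

In particular $\mathcal M_E\cong S\Sigma\times\{|\hat z|^2<2E\}\times\mathbb R$ is connected. Let $f^t$ be the flow of $Y$, and write $f=f^1$. On $S\Sigma$ we use a smooth metric adapted to $\varphi^t$, with $|X|=1$.

**Lemma 4.** *There are $\lambda>0$ and $\sigma\in(0,1]$ such that, for any $\gamma>0$ and all small $\varepsilon$, there is an invariant, uniformly $\sigma$-Hölder splitting $T\mathcal M=E^s\oplus E^c\oplus E^u$ with $\dim E^s=\dim E^u=1$ and*
$$\|Df|_{E^s}\|\le e^{-\lambda},\qquad\|Df^{-1}|_{E^u}\|\le e^{-\lambda},\qquad\|Df^{\pm1}|_{E^c}\|\le e^{\gamma}.$$
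*Normalize generators $e^s,e^u$ so that their projections to $\Sigma$ have component $1$ along the oriented unit normal to $v$. As $H\to0$ they converge uniformly to the corresponding fields of $\varphi^t$. They are uniquely integrable, their flows $h^s_t,h^u_t$ preserve each $\mathcal M_E$, and $(h^{s,u}_t)_*\mu\le C\mu$ for $|t|\le1$.*

We now fix $\alpha=\lambda\sigma/10$, then $\gamma=\alpha\sigma/10$, and then $\varepsilon$.

### 2.2 Density Points

On a compact manifold we could appeal at this point to Burns and Wilkinson (2010). Because $\mathcal M_E$ is not compact we prove what we need directly. The argument is a version of the julienne method of Grayson et al. (1994) and Burns and Wilkinson (2010), simplified by the smallness of $\gamma$.

Fix $E$, and set $r_k=e^{-4\alpha k}$ and $\bar r_k=e^{-3\alpha k}$. For $P\in\mathcal M_E$ and $L\ge1$ define
$$B_k(P,L)=\{P''\in\mathcal M_E:\ d(P,P'')\le Lr_k\},$$
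$$J_k(P,L)=\{P''\in B_k(P,L):\ d(f^iP,f^iP'')\le L\bar r_k\text{ for }0\le i\le k\},$$
and $W_k(P)=\bar r_k/\|Df^k|_{E^u(P)}\|$. A *short* stable or unstable arc is a set $\{h_tP'':|t|\le t_*\}$, where $t_*$ is small and fixed.

**Lemma 5.** *Let $P'=h^s_tP$ with $|t|\le t_*/2$. There is a constant $C$ such that, for every $L\ge1$ and all large $k$, we have $W_k(P')\le CW_k(P)$ and:*

1. *Every short unstable arc meets $J_k(P,L)$ in length at most $CLW_k(P)$.*
2. *Every short unstable arc centered in $B_k(P,L)$ meets $J_k(P,CL)$ in length at least $W_k(P)/C$.*
3. *Every short stable arc centered in $J_k(P,L)$ meets $J_k(P',CL)$ in length at least $r_k$.*

**Theorem 6.** *Suppose that a measurable set $A\subset\mathcal M_E$ is invariant, up to null sets, under each of the maps $h_t^s$, $h_t^u$ and $f^t$. Then the set of points at which $A$ has density zero is exactly invariant under all of them.*

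*Proof.* Let $h_t$ be either $h_t^s$ or $h_t^u$. Suppose that every short arc spends time at most $\ell_1$ in a set $\mathcal P$, and that every short arc centered in $\mathcal P$ spends time at least $\ell_2$ in a set $\mathcal Q$. By Lemma 4,
$$\ell_2\,\mu(A\cap\mathcal P)\le\int_{-t_*}^{t_*}\mu(A\cap\mathcal P\cap h_{-t}\mathcal Q)\,\mathrm dt\le C\int_{-t_*}^{t_*}\mu(A\cap h_t\mathcal P\cap\mathcal Q)\,\mathrm dt\le C\ell_1\,\mu(A\cap\mathcal Q).$$
We apply this three times, using parts 2, 3 and 1 of Lemma 5 in turn:
$$\frac{W_k(P)}{r_k}\,\mu\big(A\cap B_k(P,1)\big)\lesssim\mu\big(A\cap J_k(P,C)\big)\lesssim\mu\big(A\cap J_k(P',C^2)\big)\lesssim\frac{W_k(P')}{r_k}\,\mu\big(A\cap B_k(P',C^2+1)\big).$$
The radii $r_k$ form a geometric sequence, so density zero at $P'$ implies density zero at $P$. This proves invariance under $h^s$, and reversing time proves it for $h^u$. The maps $f^t$ are smooth and so preserve density points. ∎

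## 3. Exchanging Energy

In this section we show that the three flows $h^s$, $h^u$ and $f$ connect any two points of $\mathcal M_E$. Throughout, constants do not depend on $E$, and $o(1)$ denotes a quantity that tends to zero uniformly as $E\to0$.

### 3.1 Words and Paths

A *word* is a finite list of *legs*, each consisting of one of the three flows and a real duration. Given a starting point in $\mathcal M_E$, a word defines a *path*. The endpoints of all paths from $P$ form the *accessibility class* of $P$.

The same word defines a *model path* in $S\Sigma$, using $\varphi^t$ and its stable and unstable fields. By Lemma 4 and unique integrability, the $\xi$-component of a path with boundedly many legs and bounded length is within $o(1)$ of its model.

For a function $\psi$, let $\mathcal I_T(\psi)$ be the sum over the legs of a path of the following terms. A leg of $f$ contributes the integral of $\psi$ along it. A stable or unstable leg from $P$ to $P'$ contributes
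$$\int_0^{\pm T}\big[\psi(f^tP)-\psi(f^tP')\big]\,\mathrm dt,$$
with the upper sign for stable legs. We write $\mathcal I$ for the same sum along a model path with $T=\infty$. These are the cycle functionals of Katok and Kononenko (1996).

We also need real powers of words, in the manner of Yamabe (1950). Suppose that $\Gamma_s$, $0\le s\le1$, is a continuous family of words, with all durations zero at $s=0$ and with $\Gamma_1=\Gamma$. For integers $k\ge0$ put $\Gamma^{\pm(k+s)}=(\Gamma^k\Gamma_s)^{\pm1}$. After padding with legs of zero duration, $\Gamma^t$ depends continuously on $t$ in any bounded interval.

The next lemma will control the phases of the oscillators. It parallels the accessibility arguments for group extensions in Burns and Wilkinson (1999). Let $\xi_*=(0,\mathbf e_1)\in S\Sigma$.

**Lemma 7.** *There are a constant $M\ge1$, a homeomorphism $b\mapsto\xi(b)$ of $[-2,2]^3$ onto a neighborhood of $\xi_*=\xi(0)$, and a continuous family of words $\Gamma(b,\tau)$, for $(b,\tau)\in[-1,1]^3\times[-1,1]^{m+1}$, with the following property. The model path of $\Gamma(b,\tau)$ from $\xi_*$ ends at $\xi(b)$, and $|\mathcal I(\kappa_a)-M\tau_a|\le M/4$ for $0\le a\le m$.*

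### 3.2 Adiabatic Invariants at a Fixed Scale

Write $\rho=2^{-j}$ and $\delta=\delta_j$. At speeds of order $\rho$ the bumps in $Q_j$ change the amplitudes $z_a$ by about $\delta$, which is smaller than every power of $\rho$. To detect so small a change we must average away all larger features of $\Sigma$ to nearly the same accuracy.

**Lemma 8.** *The sequence $n_j$ can be chosen so that, for all large $j$, we have $\delta\ge2^{-j^2}$ and the following holds. On $\{\rho/4<R<4\rho\}\subset\mathcal M$ there are smooth complex functions $Z_a,G_a$ and real functions $\psi_a$ satisfying*
$$YZ_a=-iR\,\psi_aZ_a+G_a, \tag{2}$$
*such that:*

1. *The functions $Z_a$ and $\psi_a$ have bounded first derivatives, and $\psi_a=\kappa_a(\xi)+o(1)$.*
2. *We have $|G_a|\le Cj\delta/d$ and $|\mathrm dG_a|\le Cj\delta/d^2$, where $d=\max(\rho,\operatorname{dist}(x,0))$.*
3. *For $x$ in a fixed neighborhood of $0$, $G_a$ vanishes outside $\bigcup_iQ_i$. For $x\in Q_j$ it equals $-ie^{i\theta}R^{-1}\partial_{y_a}K$.*

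Since $R\le\sqrt{2E}$, the relevant values of $j$ tend to infinity as $E\to0$. Fix $T=j^3$, and consider a path of bounded length from $P$ to $P'$ with $R(P)\in[\rho/2,2\rho]$. Along the path, and along orbits issuing from it for $|t|\le T$, the coordinate $w\asymp\rho^{-2}$ changes by $O(T)$. Hence $R=R(P)(1+o(1))$ there, and we may define
$$\Theta_a=\mathcal I_T(R\psi_a),\qquad\zeta_a=e^{i\Theta_a}Z_a(P')-Z_a(P).$$
Under concatenation these combine as $\Theta=\Theta'+\Theta''$ and $\zeta_a=\zeta_a'+e^{i\Theta_a'}\zeta_a''$. Moreover, $|\Theta|$ is at most $C\rho$ times the length of the path.

Dropping the index $a$, put
$$\Theta_t(P)=\int_0^t(R\psi)(f^sP)\,\mathrm ds,\qquad\mathcal G(P)=\int_0^Te^{i\Theta_t(P)}G(f^tP)\,\mathrm dt .$$
By (2) we have $\mathcal G(P)=e^{i\Theta_T(P)}Z(f^TP)-Z(P)$. For a stable leg this gives the Melnikov formula
$$\zeta=\mathcal G(P)-e^{i\Theta}\mathcal G(P')+O(e^{-\lambda T}), \tag{3}$$
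and the error is $o(\delta)$. Unstable legs obey the same formula with $-T$ in place of $T$ in the integrals. For legs of $f$ we integrate (2) directly.

In unit time an orbit crosses a fixed neighborhood of $0$ a bounded number of times, along nearly straight lines and at nearly unit speed. So over any unit time interval,
$$\int|G|\,\mathrm dt\le Cj^2\delta,\qquad\int|\mathrm dG|\,\mathrm dt\le\frac{Cj\delta}{\min d}. \tag{4}$$
Consequently every path of bounded length with boundedly many legs has
$$\zeta=O(j^5\delta). \tag{5}$$

### 3.3 Constructing Kicks

To isolate a single bump in (3), we start just in front of $Q_j$ on an orbit that does not soon return. Fix $t_0>0$ so small that the disc $\{|x|\le3t_0\}$ lies in the neighborhood of Lemma 8 and misses the support of $u^0$.

**Lemma 9.** *There is a $c>0$ such that, for small $E$, every accessibility class contains a point $P_0$ with the following properties for some $j$.*

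1. *The number $R_0=R(P_0)$ lies in $[\rho/2,2\rho]$.*
2. *The vector $\xi(P_0)$ has footpoint $\rho(-2,1)$ and direction $\mathbf e_1+o(1)$.*
3. *If $d(P,P_0)=O(\rho)$ and $t_0\le|t|\le cj$, then $\operatorname{dist}(x(f^tP),0)\ge\rho^{1/2}$.*

Let $\ell=\rho(c_{a,\iota}-1)/2$, and let $\Lambda_{a,\iota}$ be the word that applies $h^u_\ell$, $h^s_\ell$, $h^u_{-\ell}$ and $h^s_{-\ell}$ in this order. We define its real powers by scaling $\ell$. Since $e^s$ and $e^u$ are Hölder, this word, its inverse and their scaled versions all move points by $O(\rho^{1+\sigma})$.

**Lemma 10.** *Started within $o(\rho)$ of $P_0$, the word $\Lambda_{a,\iota}^{\pm1}$ has $\zeta=\pm\delta\,k_{a,\iota}+o(\delta)$. The $2m$ vectors $k_{a,\iota}\in\mathbb C^m$ depend only on $P_0$ and $j$. They form a real basis whose matrix and inverse matrix are bounded.*

### 3.4 Accessibility and the Kolmogorov Property

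A single kick is smaller than the error (5), but we can repeat it a power of $1/\rho$ times.

**Theorem 11.** *For all small $E$, the space $\mathcal M_E$ is a single accessibility class.*

*Proof.* Each word acts on $\mathcal M_E$ as a homeomorphism that preserves every class, so a class with an interior point is open. Since $\mathcal M_E$ is connected, it suffices to show that every class has an interior point.

Take $P_0$ from Lemma 9 and put $L=\lceil\rho^{-\sigma/2}\rceil$. For $(\beta,b,\tau)$ in the cube $[-1,1]^{2m}\times[-1,1]^3\times[-1,1]^{m+1}$, consider the path from $P_0$ that follows first each of the words $\Lambda_{a,\iota}^{L\beta_{a,\iota}}$ and then $\Gamma(b,\tau)$.

In the first part of this path every loop starts within $O(L\rho^{1+\sigma})=o(\rho)$ of $P_0$, so Lemma 10 applies to each complete loop. There are at most $2m$ scaled loops, and they obey (5). The total length is $O(L\rho)=o(1)$, so this part contributes $o(\rho)$ to $\Theta$ and $o(1)$ to the increment $\Delta\theta$. The second part also obeys (5). Since $j^5=o(L)$, the whole path has
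$$\zeta=L\delta\Big(\sum_{a,\iota}\beta_{a,\iota}k_{a,\iota}+o(1)\Big).$$

The second part stays within $o(1)$ of the model path from $\xi_*$. The functions $R\psi_a/R_0$ equal $\kappa_a+o(1)$ and are uniformly Lipschitz, so the integrands defining $\Theta_a/R_0$ are dominated by $Ce^{-\lambda|t|}$. Using also $Y\theta=1/R$, we obtain
$$\xi_{\rm end}=\xi(b+o(1)),\qquad R_0\,\Delta\theta=\mathcal I(\kappa_0)+o(1),\qquad\Theta_a/R_0=\mathcal I(\kappa_a)+o(1).$$

Now map $(\beta,b,\tau)$ to the triple consisting of the coordinates of $\zeta/(L\delta)$ in the basis $k_{a,\iota}$, the $b$-coordinates of $\xi_{\rm end}$, and $M^{-1}(R_0\Delta\theta,\Theta/R_0)$. This map is continuous. By Lemma 7 it is within $1/2$ of the identity in the supremum norm once $E$ is small. Brouwer's theorem then shows that its image contains the concentric cube of half the size.

Restrict to target values with $\Theta=0$. For these, $Z_{\rm end}=Z(P_0)+\zeta$. Hence, if $\mathcal K$ is the compact set of all endpoints and $F=(\xi,\theta,Z)$, the set $F(\mathcal K)$ has an interior point.

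The map $F$ is smooth between manifolds of the same dimension $2m+4$. If $\mathcal K$ were nowhere dense, the image of its regular points would be meager. The image of its critical points is compact and, by Sard's theorem, null. So $F(\mathcal K)$ would be meager, a contradiction. Thus $\mathcal K$, which lies in the class of $P_0$, has an interior point. ∎

To finish we use Theorem B of Ledrappier and Young (1985). It concerns a $C^2$ diffeomorphism of a compact manifold with an invariant Borel probability measure, and the *stable set* of a point, meaning the points whose forward orbits approach its orbit exponentially fast. The theorem states that the Pinsker $\sigma$-algebra agrees, up to null sets, with the $\sigma$-algebra of measurable unions of stable sets, and likewise with that of unions of unstable sets.

*Proof of Theorem 1.* Let $A_0\subset H^{-1}(E)$ belong to the Pinsker $\sigma$-algebra of $\Phi_1$. Define $\pi:\mathcal M_E\to H^{-1}(E)$ by applying $\Phi_{-\theta}$ to the physical state, and put $A=\pi^{-1}A_0$. This set is invariant under $f^t$.

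Let $P$ and $P'$ lie on one stable leaf. The physical states of $f^tP$ and $f^tP'$ approach each other exponentially fast in $t$, and so do their clocks $\theta$. We have $t=\int R\,\mathrm d\theta$, and by Birkhoff's theorem the time average of $R$ is positive almost everywhere. So for almost every $P$, the point $\pi P'$ lies in the stable set of $\pi P$.

The cited theorem and Lemma 4 now show that $A$ is invariant, up to null sets, under each $h_t^s$, and in the same way under each $h_t^u$. If the complement of $A$ is not null, then $A$ has density zero at some point. By Theorems 6 and 11 it has density zero at every point, and so it is null. Hence $A_0$ is trivial. ∎

## 4. Future Directions

Our potential is engineered, and Theorem 1 says nothing about gases of identical particles with pair interactions. Three features of the construction seem particularly worth relaxing.

First, the energy range is arbitrary but bounded. At high energies the normal oscillations are no longer fast compared with the motion along $\Sigma$, and Lemma 3 fails.

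Second, the bumps are smooth but not analytic. For an analytic surface our method would need lower bounds on exponentially small exchanges of energy.

Finally, the density argument gives no rate of mixing. Since slow particles exchange energy more slowly than any power of their speed, we expect the true rate to be extremely poor.

## Appendix A: Proofs

### A Formal Normal Form

Lemmas 3 and 8 rest on the classical averaging of a fast oscillation, as applied to constraints by Benettin et al. (1987). We grade functions of $(x,p,z)$ by their degree as polynomials in $p$. The Poisson bracket of terms of degrees $d$ and $d'$ has parts of degrees $d+d'-1$ and $d+d'$.

Write $H_0=\frac12|z|^2$ and $\mathcal L_\chi=\{\cdot,\chi\}$. Let $\bar F$ be the average of $F$ over $z\mapsto e^{-it}z$, and put
$$\mathcal SF=\frac1{2\pi}\int_0^{2\pi}(t-\pi)F(e^{-it}z)\,\mathrm dt,\qquad\text{so that}\qquad\{\mathcal SF,H_0\}=F-\bar F .$$
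For a formal series $\chi=\sum_{d\ge2}\chi_d$, the part of degree $d\ge2$ of $e^{\mathcal L_\chi}H$ is $\{H_0,\chi_d\}+F_d$. Here $F_2=K$, and $F_d$ depends only on $\chi_2,\dots,\chi_{d-1}$. Taking $\chi_d=\mathcal SF_d$ gives
$$e^{\mathcal L_\chi}H=H_0+\bar K,\qquad\bar K=\sum_{d\ge2}\bar F_d .$$

This recursion is local in $x$, and near each $x\neq0$ it involves at most one $z_a$. Hence each $\bar F_d$ depends on $z$ only through the actions $I_a=\frac12|z_a|^2$. It is smooth in them, because a radial function on $\mathbb C$ satisfies $\partial_IF=\int_0^1t\,(\Delta F)(tz)\,\mathrm dt$. Expanding (1),
$$\bar F_2=\tfrac12|p|^2+\tfrac32\sum_aI_a|S_ap|^2+O(|z|^4|p|^2). \tag{6}$$

Define the formal series $\tilde z_a=e^{-\mathcal L_\chi}z_a$ and $\omega_a=e^{-\mathcal L_\chi}\partial_{I_a}\bar K$. The second is real, both $\tilde z_a-z_a$ and $\omega_a$ start in degree two, and
$$\{\tilde z_a,H\}=-i(1+\omega_a)\tilde z_a. \tag{7}$$

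### Proof of Lemma 2

Near some point, write the Donnay–Pugh surface as the graph of a function over its tangent plane. Multiply this function by a cutoff that vanishes for $|x|\le t$ and equals one for $|x|\ge2t$. As $t\to0$ the induced metrics converge in $C^1$, stay bounded in $C^2$, and are unchanged outside the disc of radius $2t$.

A geodesic of unit length spends time $O(t)$ in this disc, so by the variational equation the time-one maps converge in $C^1$. The cone criterion shows that the flow is Anosov for small $t$. This gives $\Sigma_0$ and $D$.

Periodic orbits are dense, so there are geometrically distinct closed geodesics $\gamma_0,\dots,\gamma_m$ meeting $D$. For $1\le a\le m$ choose disjoint small discs $D_a\subset D$, each meeting $\bigcup_b\gamma_b$ in a single diameter that belongs to $\gamma_a$. In coordinates where this diameter is $\{x_2=0\}$, let $u_a^0=t_ax_2U_a(x)$. Here $U_a$ is a bump supported in $D_a$ and positive at its center, and $t_a\neq0$ is small.

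The diameter is a straight segment in the new surface, so each $\gamma_b$ remains a closed geodesic of the same length. The integral $\int_{\gamma_a}\kappa_a$ increases by some $\Delta_a>0$, because $\partial_1\partial_2u_a^0$ does not vanish identically on the diameter. No other entry of the matrix changes.

For $a\ge2$, the only nonzero integral of $\kappa_a$ is $\Delta_a$. The remaining $2\times2$ minor is a nonconstant affine function of $\Delta_1$, so it is nonzero for all small $t_1\ne0$. Finally, choose the origin away from the geodesics and the discs. ∎

### Proof of Lemma 3

Let $\Psi$ be the time-one map of $\chi_2+\dots+\chi_6$, and use $\Psi^{-1}$ as new canonical coordinates. In these coordinates,
$$H=H_0+\bar F_2+\dots+\bar F_6+O(|p|^7).$$
The generating vector field vanishes on $\{p=0\}$. In the polar variables $(x,p/|p|,|p|,z)$ it is smooth up to $|p|=0$, and so is $\Psi$. The map $\Psi$ changes $p$ and $z$ by $O(|p|^2)$. It changes $x$ by $O(|p|(|z|+|p|))$, because $\chi_2=O(|z||p|^2)$.

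In the new coordinates define $\xi=(x,p/|p|)$, $\hat z=e^{i\theta}z$ and $R=\sqrt{2(H-H_0)}$. By (6), the ratio $R/|p|$ is smooth in the polar variables and equals $1+O(|z|^2+|p|)$. So $R$ can replace $|p|$ as a coordinate. Since $\partial_w=-\frac12R^3\partial_R$, part 1 follows.

Let $*$ denote a function of $(\xi,z,R)$ that is smooth up to $R=0$. Hamilton's equations give
$$Y\xi=X+\sum_aI_a*{}+R*,\qquad Y\hat z=e^{i\theta}R*,\qquad YI_a=R^6*,\qquad Yw=2R^{-4}\,YH_0=R^2* .$$
The remainder $O(|p|^7)$ contributes $R^5*$ to $Y\xi$, and the other terms depend on $z$ only through the actions. This proves parts 2 and 3.

Finally, $\mathrm dx\,\mathrm dp\,\mathrm dz$ is a positive multiple of type $*$ of $R\,\mathrm dR\,\mathrm d\xi\,\mathrm dz=\mathrm dH\,\mathrm d\xi\,\mathrm dz$. The time change multiplies the invariant measure by $R$, which gives part 4. ∎

### Proof of Lemma 4

The derivative of $\sqrt w$ is $R/2$. By Lemma 3, for $|t|\le1$ the derivative $Df^t$ is therefore within $O(\sqrt H)$ of $D\varphi^t\oplus\mathrm{Id}$. The second derivatives are bounded, and both estimates hold on a neighborhood of $\mathcal M$ of uniform width. The cone criterion gives the splitting, the rates, and the convergence as $H\to0$.

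Each of $E^s$, $E^u$, $E^s\oplus E^c$ and $E^c\oplus E^u$ is determined to within $Ce^{-\lambda k/2}$ by $k$ steps of the derivative cocycle. For points at distance $d$, these steps differ by at most $e^{Ck}d$. Taking $k$ to be a small multiple of $\log(1/d)$ gives a Hölder exponent independent of $\varepsilon$.

The Hadamard–Perron theorem (Katok and Hasselblatt, 1995, Theorem 6.2.8) requires only uniform charts along an orbit. It gives a local curve through each point, consisting of the points whose iterates converge at the strong stable or strong unstable rate. Every integral curve of $e^s$ or $e^u$ has this property, so the fields are uniquely integrable. Their flows preserve $H$, which is a Lipschitz first integral of $f^t$.

For the last claim we follow Pesin and Sinai (1982). Let $e_0$ be a smooth field on $S\Sigma$ close to the unstable field of $\varphi^t$, regarded as a field on $\mathcal M_E$. Its $\mu$-divergence is bounded by Lemma 3. Write $(f^k)_*e_0=g_ke_k$, where $e_k$ is normalized like $e^u$. Contraction of the unstable cones gives $e_k\to e^u$ uniformly, and
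$$\log g_k(P)=\sum_{i=1}^k\log\|Df|_{E^u(f^{-i}P)}\|+O(1).$$
Unit arcs of $e_k$ contract exponentially under $f^{-i}$ for $i\le k$, and the summands are Hölder. So $\log g_k$ has bounded oscillation on these arcs. Since
$$\operatorname{div}e_k=g_k^{-1}(\operatorname{div}e_0)\circ f^{-k}-e_k(\log g_k),$$
the flows of $e_k$ have Jacobians bounded above and below for $|t|\le1$. They converge pointwise to $h^u_t$, and Fatou's lemma gives $(h^u_t)_*\mu\le C\mu$. The stable case is the same. ∎

### Proof of Lemma 5

Write $r=r_k$ and $\bar r=\bar r_k$. The function $\log\|Df|_{E^u}\|$ is Hölder. Hence $W_k(P')\asymp W_k(P)$, and $W_k$ varies by a bounded factor among orbits that stay $O(\bar r)$-close for $k$ steps.

For a point $P''$, put $v_i=\exp_{f^iP}^{-1}(f^iP'')$. Then
$$v_{i+1}=Df\,v_i+O(|v_i|^2), \tag{8}$$
and superscripts will denote components in the splitting.

*Part 1.* Take two points of $J_k(P,L)$ on a short unstable arc. Each iterate multiplies lengths by a bounded factor, and small arcs have length comparable to the distance between their ends. By induction, the first $k$ images of the arc between the two points have length $O(L\bar r)$. Pulling back from time $k$ gives the claim.

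*Part 2.* The given arc contains a subarc on which $v_0^u$ runs across $[-\bar r,\bar r]$. On it the other components are $O(Lr+\bar r^{1+\sigma})$. As long as $|v_i^u|\le\bar r$, equation (8) keeps those components below $Ce^{\gamma k}(Lr+\bar r^{1+\sigma}+k\bar r^2)=o(\bar r)$. At each step the two ends of the subarc are pushed beyond $\pm\bar r$.

Nested subarcs therefore give a point with $|v_i|\le C\bar r$ for all $i\le k$ and with $v_k^u=0$. Solving (8) backwards gives $v_0^u=O(\bar r^2)$, so this point lies within $CLr$ of $P$. The unstable segment around it whose $k$th image has length $\bar r$ has length comparable to $W_k(P)=o(r)$, and it lies in $J_k(P,CL)$.

*Part 3.* Let $P''\in J_k(P,L)$, with displacements $v_i$ from the orbit of $P$. On its short stable arc take the point whose displacements $\tilde v_i$ from the orbit of $P'$ satisfy $\tilde v_0^s=0$. Stable contraction gives $|\tilde v_i|\le L\bar r+Ct_*e^{-\lambda i}$. These vectors are all small, and $|\tilde v_k|\le2L\bar r$.

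Put $m_i=\max(|\tilde v_i^c|,|\tilde v_i^u|)$. For small $t_*$, induction with (8) gives $|\tilde v_i^s|\le m_i$ and $m_{i+1}\ge e^{-2\gamma}m_i$. Hence $|\tilde v_i|\le CLe^{2\gamma k}\bar r$ for all $i\le k$. The nonlinear terms in (8) therefore accumulate to at most $O(ke^{5\gamma k}\bar r^2)=o(r)$.

Let $\Pi_i:E^c(f^iP)\to E^c(f^iP')$ be parallel transport followed by projection, and set $\mathcal H_i=Df^{-i}\,\Pi_i\,Df^i$. Hölder continuity gives $\|\mathcal H_{i+1}-\mathcal H_i\|\le Ce^{(2\gamma-\lambda\sigma)i}$, so the $\mathcal H_i$ are bounded. It also gives $\tilde v_k^c=\Pi_kv_k^c+O(e^{-\lambda\sigma k})$. Pulling back to time zero,
$$\tilde v_0^c=\mathcal H_kv_0^c+o(r)=O(Lr).$$
Equation (8) now yields
$$\tilde v_i^c=o(\bar r),\qquad\tilde v_i^s=o(r),\qquad|\tilde v_i^u|\le CL\bar re^{-\lambda(k-i)}+o(r).$$
So our point lies in $J_k(P',CL)$. After enlarging $C$, so does the stable segment of length $r$ around it. ∎

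### Proof of Lemma 7

By local product structure, nearby points of $S\Sigma$ are joined by a unique small path with one stable, one unstable and one flow leg, and this path depends continuously on its ends. Call it *canonical*. The rescaled durations of canonical paths from $\xi_*$ give the chart $\xi(b)$.

Call a closed model path at $\xi_*$ *null* if its word can be deformed to the word with zero durations through words whose paths are closed. We claim that the vectors $(\mathcal I(\kappa_a))_{a=0}^m$ of null paths span $\mathbb R^{m+1}$.

Otherwise some nontrivial linear combination $\psi$ of the $\kappa_a$ has $\mathcal I(\psi)=0$ on all null paths. A small triangle of canonical paths, joined to $\xi_*$ by a tail, is null: first shrink the triangle and then retract the tail. So $\mathcal I(\psi)$ on canonical paths is a local cocycle, and it defines a homomorphism $\pi_1(S\Sigma)\to\mathbb R$. On a closed geodesic this homomorphism takes the value $\int\psi$.

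Rotating $v$ by $\pi$ shows that the reversed geodesic is freely homotopic in $S\Sigma$ to the inverse loop. But $\psi$ is even in $v$, so both orientations give the same integral. Hence $\int_{\gamma_b}\psi=0$ for all $b$, which contradicts Lemma 2.

Choose null words $\Gamma_0,\dots,\Gamma_m$ whose vectors $A_0,\dots,A_m$ form a basis. The path of $\Gamma_i^t$ is closed and has vector $tA_i+O(1)$, uniformly in $t\in\mathbb R$. Write $M\tau=\sum_it_iA_i$, and let $\Gamma(b,\tau)$ consist of the words $\Gamma_i^{t_i}$ followed by the canonical path to $\xi(b)$. Its vector is $M\tau+O(1)$, and we take $M$ large. ∎

### Proof of Lemma 8

Put $N=n_j$. Truncate $\tilde z_a$ and $\omega_a$ after degree $N$, and over each $Q_i$ with $i\ge j$ replace them by $z_a$ and $0$. The resulting functions $\tilde z_a^j$ and $\omega_a^j$ are smooth, because near $0$ all correction terms are supported on the bumps. Define
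$$g_a=\{\tilde z_a^j,H\}+i(1+\omega_a^j)\tilde z_a^j,\qquad Z_a=e^{i\theta}\tilde z^j_a,\qquad\psi_a=\omega_a^j/R^2,\qquad G_a=e^{i\theta}g_a/R .$$
Then (2) and part 3 hold. By (7), outside $\bigcup_{i\ge j}Q_i$ the function $g_a$ has only terms of degrees between $N+1$ and $2N$.

Consider $Q_i$ and put $\ell=2^{-i}$. Call a term of degree $k$ *controlled* if each of its coefficients $F$ satisfies
$$|\partial_x^{\mathbf a}\partial_z^{\mathbf b}F|\le C_{k,\mathbf a,\mathbf b}\,\delta_i\,\ell^{-k-|\mathbf a|}.$$
The function $K-\frac12(p_1^2+p_2^2)$ is controlled. Since $\delta_i\le\ell^2$, products and brackets of controlled terms are controlled. The property is also preserved by averaging, by $\mathcal S$, by $\partial_{I_a}$, by multiplication by $z_a$, and by brackets with $z_a$, $H_0$ and $\frac12(p_1^2+p_2^2)$.

Thus all terms of $\tilde z_a-z_a$, $\omega_a$ and $g_a$ are controlled, with constants independent of $i$ and of the sequence $(n_j)$. Away from the rectangles these terms do not depend on the sequence at all. Let $C_N$ bound the constants that arise up to degree $2N$. We choose $n_j\to\infty$ so slowly that $n_j\le j$ and $C_{n_j}\le j$ for large $j$. Then $\delta\ge\rho^N\ge2^{-j^2}$. By Lemma 3, passing to the coordinates of $\mathcal M$ costs only a constant factor.

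We check part 2 in three regions, recalling that $|p|\asymp\rho$.

- On $Q_i$ with $i<j$ we have $d\asymp\ell$ and $\delta_i\le\delta(\ell/\rho)^N$. So $|G_a|\le Cj\,\delta_i(\rho/\ell)^{N+1}/\rho\le Cj\delta/\ell$, and one derivative costs a factor $C/\ell$.
- On $Q_i$ with $i\ge j$ we have $d\asymp\rho$ and $\delta_i\le\delta(\ell/\rho)^6$. So $|G_a|\le C\delta_i\rho/\ell^2\le C\delta/\rho$ and $|\mathrm dG_a|\le C\delta_i\rho/\ell^3\le C\delta/\rho^2$.
- Elsewhere both quantities are at most $Cj\rho^N\le Cj\delta$.

The same bounds, together with $\delta_i\le\ell^6$, show that $\tilde z_a^j-z_a$ is $O(j\rho^2)$ in $C^1$. They also show that the terms of degree at least three contribute $O(j\rho)$ to $\psi_a$ in $C^1$. By (6), the term of degree two contributes $\kappa_a+O(\sqrt H)$, with bounded derivative. Removing that term over the $Q_i$ with $i\ge j$ changes it by $O(\rho)$ in $C^1$. This proves part 1. ∎

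### Proof of Lemma 9

Take any $P_1$ in the class and choose $j$ with $R(P_1)/\rho\in[2^{-1/2},2^{1/2}]$. By compactness, a model path of bounded length with boundedly many legs joins $\xi(P_1)$ to $\xi_*$. Follow it with the canonical paths and apply Brouwer's theorem. This shows that $P_1$ can be joined, by a similarly bounded path, to a point over any prescribed $\xi$ near $\xi_*$.

Along such a path $R$ changes by $O(\rho^3)$. The actions change by $O(j^2\rho^6)$: on a stable or unstable leg, flow both ends for time $\pm j^2$ and use part 3 of Lemma 3. Let $X'$ be the field on $S\Sigma$ obtained from that part by freezing $R$ and the actions at their values at $P_1$. For $|t|\le j$, the $\xi$-component of the orbit of the endpoint follows $X'$ to within $C\rho^2e^{C|t|}$. The field $X'$ is $o(1)$-close to $X$ in $C^1$ and is bounded in $C^2$.

Let $\Xi(v,t)\in\Sigma$ be the footpoint at time $t$ of the $X'$-orbit of $(\rho(-2,1),v)$. We claim that $|\det D\Xi|$ is bounded below for $|t|\ge t_0/2$. On a bounded time interval this follows from the absence of conjugate points, by continuity. After a fixed time, the derivative with respect to $v$ has entered a narrow unstable cone, where it remains and grows. Vectors in this cone project to vectors uniformly transverse to the velocity. Negative times are treated in the same way.

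The first two derivatives of $\Xi$ are at most $e^{C|t|}$. Hence the region $t_0/2\le|t|\le cj+1$ splits into $O(e^{Ccj})$ cells on each of which $\Xi$ is injective. The preimage of the disc $\{|x|\le3\rho^{1/2}\}$ therefore has area $O(e^{Ccj}\rho)$.

An orbit that enters $\{|x|\le2\rho^{1/2}\}$ spends time at least $\rho^{1/2}$ in the larger disc. The directions $v$ for which this happens with $t_0\le|t|\le cj$ thus have measure $O(e^{Ccj}\rho^{1/2})$, which is $o(1)$ for small $c$.

Choose a direction $v=\mathbf e_1+o(1)$ outside this set, and let $P_0$ be the point reached over it. Orbits starting within $O(\rho)$ of $P_0$ stay within $O(\rho e^{Ccj})=o(\rho^{1/2})$ of its orbit for $|t|\le cj$. This proves part 3. ∎

### Proof of Lemma 10

Consider a stable leg of the loop, from $P$ to $P'$. It has length $O(\rho)$, so $\Theta$ and $\Theta_t(P)-\Theta_t(P')$ are $O(\rho^2)$. By (3) and (4),
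$$\zeta=\int_0^Te^{i\Theta_t(P)}\big[G(f^tP)-G(f^tP')\big]\,\mathrm dt+o(\delta).$$
For $t\ge t_0$ we bound the difference by integrating $\mathrm dG$ along the image of the leg, which has length $O(\rho e^{-\lambda t})$. By (4) and Lemma 9, the interval $[t_0,cj]$ contributes $O(j\delta\rho^{1/2})$ and the interval $[cj,T]$ contributes $O(j\delta e^{-\lambda cj})$. Both are $o(\delta)$. So only the times in $[0,t_0]$ matter for stable legs, and likewise only those in $[-t_0,0]$ for unstable legs.

Near $P_0$ both $e^s$ and $e^u$ project to $\mathbf e_2+o(1)$. Up to $o(\rho)$, the successive corners of the loop therefore have $x_1=-2\rho$ and
$$x_2/\rho=1,\quad\tfrac12(1+c_{a,\iota}),\quad c_{a,\iota},\quad\tfrac12(1+c_{a,\iota}),\quad1 .$$
Their directions are $\mathbf e_1+o(1)$. Orbits are straight outside the bumps, and a bump in $Q_j$ deflects them by $o(1)$.

For $|t|\le t_0$ these orbits miss every $Q_i$ with $i\ne j$. Indeed, the smaller rectangles lie below the height $0.75\rho$. A larger rectangle lies above the height $1.3\cdot2^{-i}$, while the orbits pass under it below the height $(0.75+o(1))2^{-i}$. Since $\frac12(1+c_{a,\iota})<1.25$, the only orbit that meets a bump is the forward orbit of the middle corner. It meets only the bump of $u_a$ centered at $\rho(\iota,c_{a,\iota})$.

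Along this crossing we have $\theta=\theta_0+t/R_0+o(1)$, where $\theta_0=\theta(P_0)$, and $\Theta_t=o(1)$. By (1), $\partial_{y_a}K=R_0^2\big(\partial_1^2u_a+o(\delta/\rho^2)\big)$, and $\partial_{y_b}K=0$ for $b\neq a$. The middle corner is the end of a stable leg of $\Lambda_{a,\iota}$. Up to $o(\delta)$, only the $a$th component of $\zeta$ is therefore nonzero, and two integrations by parts give
$$\zeta_a=ie^{i\theta_0}R_0\int e^{it/R_0}\,\partial_1^2u_a(t-2\rho,\rho c_{a,\iota})\,\mathrm dt=-\frac{ie^{i\theta_0}}{R_0}\int e^{it/R_0}\,u_a(t-2\rho,\rho c_{a,\iota})\,\mathrm dt .$$
With $\Omega=\rho/R_0\in[\frac12,2]$, this says that $\zeta=\delta k_{a,\iota}+o(\delta)$, where
$$k_{a,\iota}=-i\,\Omega\,e^{i\theta_0+i\Omega(2+\iota)}\Big(\int\cos(\Omega s)\,U(s,0)\,\mathrm ds\Big)\,\mathbf e_a .$$
For the inverse word the middle corner is the beginning of a stable leg, and the sign is reversed.

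The last integral is bounded below because $\Omega h<1/50$. The arguments of $k_{a,0}$ and $k_{a,1}$ differ by $\Omega$, which lies in a compact subinterval of $(0,\pi)$. Hence the vectors $k_{a,\iota}$ form a uniformly nondegenerate real basis of $\mathbb C^m$. ∎
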